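\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Definition}[Proposition]{Definition}
\newcounter{mt}
\renewcommand{\themt}{\Alph{mt}}
\newtheorem{MainTheorem}[mt]{Theorem}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\calL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Mixing times and diameters of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random walk on a vertex-transitive graph of degree $\Delta$ and diameter $D$ has relaxation time $O(\Delta D^2)$. A well-known problem, usually attributed to Peres, asks whether the mixing time obeys the same bound. We show that it does not. For every $\Delta\geq3$ and every large $D$ we construct a Cayley graph of a finite $2$-group, of degree $\Delta$ and diameter at most $D$, whose mixing time is at least $c\Delta D^2\log(D\log\Delta)$.

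The examples can be described using the gauge action on Maurer--Cartan forms. The same method shows that Brownian motion on compact Lie groups satisfies no dimension-free bound of this kind, and that the optimal constant in Li's eigenvalue estimate for homogeneous manifolds is at most $\pi^2/2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $\Gamma$ be a finite connected vertex-transitive graph of degree $\Delta$ and diameter $D$. The lazy random walk on $\Gamma$ stays put with probability $\frac12$, and otherwise moves to a uniformly chosen neighbour. Its \emph{mixing time} $\tmix$ is the first time at which its law is within total variation distance $\frac14$ of the uniform measure.

A classical path argument shows that the relaxation time of the walk, that is the inverse of its spectral gap, is $O(\Delta D^2)$; see \cite{dsc_comparison} and \cite[Theorem 13.26]{levin_peres}. Consequently
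\begin{equation}\label{eq:known}
\tmix\leq C\Delta D^2\log|\Gamma|.
\end{equation}
One of the open problems in \cite[Chapter 26]{levin_peres}, usually attributed to Peres, asks whether the logarithm can be removed: is there a universal constant $C$ such that
\begin{equation}\label{eq:question}
\tmix\leq C\Delta D^2
\end{equation}
for all vertex-transitive graphs?

Such a bound is known in several important cases. Diaconis and Saloff-Coste \cite{dsc_moderate} showed that the mixing time is of order $D^2$ for bounded degree Cayley graphs of moderate growth, which include those of nilpotent groups of bounded class. Breuillard and Tointon \cite{breuillard_tointon} proved that moderate growth is automatic when $D$ is at least a fixed power of $|\Gamma|$. More recently, M\"unch and Salez \cite{muench_salez} established \eqref{eq:question} for graphs of non-negative Ollivier curvature, and thus for all abelian Cayley graphs. We are not aware of an earlier counterexample.

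In this paper we show that \eqref{eq:question} fails in every degree $\Delta\geq3$, already for nilpotent groups.

\begin{MainTheorem}\label{mthm:graphs}
There are absolute constants $c>0$ and $D_0$ with the following property. For all integers $\Delta\geq3$ and $D\geq D_0$, there is a Cayley graph of a finite $2$-group, of degree $\Delta$ and diameter at most $D$, such that
\[
\tmix\geq c\,\Delta D^2\log(D\log\Delta).
\]
\end{MainTheorem}

For $\Delta=3$ we obtain cubic Cayley graphs with $\tmix\geq cD^2\log D$. Fixing $D$ instead, we see that no bound of the form $\tmix\leq\Delta f(D)$ holds, whatever the function $f$. Since $|\Gamma|\leq\Delta^{D+1}$, the factor $\log|\Gamma|$ in \eqref{eq:known} cannot be replaced by anything of smaller order than $\log\log|\Gamma|$. We do not know whether $\log\log|\Gamma|$ suffices.

Gauge transformations also appear in the work of Bernig, Faifman, and Kotrbat\'y \cite{bfk}. They compute the volume of tubes in a Lie group by applying the gauge action to a Maurer--Cartan element and expanding the result in a parameter $\epsilon$. Two steps of our argument resemble this device, although we need none of their theorems.

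Suppose that a subgroup $K$ can be traversed quickly, and that there is one further direction of motion $X$. A gauge transformation with values in $K$ turns $X$ into any of its conjugates at almost no cost. Distances are therefore governed by the \emph{convex hull} of the orbit of $X$. For the random walk, a second gauge transformation and an expansion in $\epsilon$ show that the diffusion is controlled by the \emph{mean square} of the orbit. We arrange for the orbit to be $\{\pm1\}^k$. The convex hull is then a cube, so a geodesic can adjust $k$ coordinates simultaneously. The mean square is the identity matrix, so the walk behaves like $k$ independent diffusions and loses a factor $\log k$.

The mechanism is most transparent in Lie groups. For a compact riemannian manifold, define $\tmix$ as above, using the diffusion generated by the Laplace--Beltrami operator. Eldredge, Gordina, and Saloff-Coste \cite{egs} conjectured heat kernel bounds that are uniform over the left-invariant metrics on a fixed compact connected Lie group $G$, and proved them for $\mathrm{SU}(2)$. Such bounds give $\tmix\leq C(G)\diam^2$. The constant cannot be independent of the group.

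\begin{MainTheorem}\label{mthm:brownian}
For every $k\geq1$ there is a left-invariant riemannian metric on $\mathrm{SO}(3)^k$ with $\diam\leq4\pi$ and $\tmix\geq\frac14\log k-2$.
\end{MainTheorem}

The riemannian counterpart of the relaxation time bound is Li's inequality \cite{li}, which states that $\lambda_1\diam^2\geq\pi^2/4$ on every compact homogeneous manifold; see \cite{judge_lyons} for a refinement. Under non-negative Ricci curvature the sharp constant is $\pi^2$, by a theorem of Zhong and Yang \cite{zhong_yang}. Lauret \cite{lauret} showed that the bound $\pi^2$ also holds for all left-invariant metrics on $\mathrm{SU}(2)$. Our last theorem shows that it fails on $\mathrm{SU}(3)$.

\begin{MainTheorem}\label{mthm:li}
For every $n\geq1$, the infimum of $\lambda_1\diam^2$ over the left-invariant riemannian metrics on $\mathrm{SU}(n+1)$ is at most $\frac{\pi^2}2\left(1+\frac1n\right)$. In particular, the optimal constant in Li's inequality lies between $\pi^2/4$ and $\pi^2/2$.
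\end{MainTheorem}

Several ingredients are borrowed. Generating sets that operate on different time scales were used by Hermon and Kozma \cite{hermon_kozma} to study the sensitivity of mixing times. In the cubic examples $K$ is a lamplighter group, cf.\ \cite{peres_revelle}. The expansion of twisted transition operators is familiar from random walks on crystal lattices \cite{kotani_sunada}. The lower bounds on total variation use the standard second moment method \cite[Section 7.3]{levin_peres}.

\subsection{Plan of the paper}
In Section \ref{sec:gauge} we recall the gauge action and record two elementary lemmas. Theorems \ref{mthm:brownian} and \ref{mthm:li} are proved in Section \ref{sec:lie}. In Section \ref{sec:affine} we introduce the finite groups that replace $\mathrm{SO}(3)^k$. The cubic examples are constructed in Section \ref{sec:cubic}. In Section \ref{sec:large} we treat large degrees and complete the proof of Theorem \ref{mthm:graphs}.

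\section{The gauge action}\label{sec:gauge}

In this section we collect the two tools that are common to all our examples. The first bounds distances from above, and the second bounds mixing times from below. Throughout the paper, $c$ and $C$ denote positive absolute constants which may change from line to line.

\subsection{Paths}
Let $\gamma$ be a path in a Lie group $G$, with Maurer--Cartan form $\omega=\gamma^{-1}d\gamma$. If $h$ is another path, then $\gamma h^{-1}$ has Maurer--Cartan form
\[
h*\omega=\Ad(h)\omega-dh\,h^{-1}.
\]
For $h=e^a$ this is the series $\omega+\sum_{n\geq0}\frac{(\ad a)^n}{(n+1)!}([a,\omega]-da)$ used in \cite{bfk}.

Taking $\omega=X\,dt+h^{-1}dh$ gives $h*\omega=\Ad(h)X\,dt$. Thus one can move with the variable velocity $\Ad(h(t))X$, paying only for the velocity $X$ and for the length of $h$. We will use piecewise constant $h$, for which this observation makes sense in any group. We write $|g|$ for the distance from the identity to $g$ in a left-invariant metric.

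\begin{Lemma}\label{lem:gauge}
Let $w_1,\dots,w_N$ and $h_1,\dots,h_N$ be group elements with $|h_j|\leq R$. Then
\[
\Big|\prod_{j=1}^Nh_jw_jh_j^{-1}\Big|\leq\sum_{j=1}^N|w_j|+2NR.
\]
\end{Lemma}

\proof
The function $|\cdot|$ is subadditive and invariant under inversion.
\endproof

\subsection{A test statistic}

\begin{Lemma}\label{lem:test}
Let $\mu,\nu$ be probability measures on the same space and $F$ a real function such that
\[
\E_\mu F=0,\qquad\Var_\mu F\leq k,\qquad\E_\nu F\geq16\sqrt k,\qquad\Var_\nu F\leq4k.
\]
Then $\mu(F\geq8\sqrt k)\leq\frac1{64}$ and $\nu(F\geq8\sqrt k)\geq\frac{15}{16}$. In particular, the total variation distance between $\mu$ and $\nu$ exceeds $\frac12$.
\end{Lemma}

\proof
Apply Chebyshev's inequality to each measure.
\endproof

\section{Brownian motion on compact Lie groups}\label{sec:lie}

In this section we prove Theorems \ref{mthm:brownian} and \ref{mthm:li}. The proof of the former is the model for the discrete construction, which does not depend on it logically.

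Let $G$ be a compact connected Lie group, and let $Y_1,\dots,Y_N$ span its Lie algebra $\g$. The quadratic form $p\mapsto\sum_jp(Y_j)^2$ on $\g^*$ defines a left-invariant metric, which we call the metric \emph{generated} by the $Y_j$. In this metric the vector $\sum_jt_jY_j$ has length at most $(\sum_jt_j^2)^{1/2}$. Since $G$ is unimodular, the Laplace--Beltrami operator is $\calL=\sum_jY_j^2$, where the $Y_j$ act as left-invariant vector fields.

\subsection{The mixing time}

\proof[Proof of Theorem \ref{mthm:brownian}]
Define $E_1,E_2,E_3\in\mathfrak{so}(3)$ by $E_jv=e_j\times v$, and let $E_j^{(i)}$ be the copy of $E_j$ in the $i$-th factor of $G=\mathrm{SO}(3)^k$. Put $X=\sum_iE_1^{(i)}$ and $Z_i=E_3^{(i)}$. Consider the metric generated by $X$, the vectors $\sqrt kZ_i$, and the vectors $E_j^{(i)}/\sqrt2$. Then
\[
\calL=X^2+k\sum_iZ_i^2+\frac12\sum_{i,j}\big(E_j^{(i)}\big)^2.
\]

Let $K$ be the torus generated by the $Z_i$. Its elements have the form $\exp(\sum_it_iZ_i)$ with $|t_i|\leq\pi$, so $|z|\leq\pi$ for all $z\in K$. The element $r=\exp(\pi X/2)$ satisfies $|r|\leq\pi/2$, and $rKr^{-1}$ consists of the rotations about $e_2$ in each factor. Using Euler angles we get $G=K\,(rKr^{-1})\,K$. Hence $\diam\leq4\pi$ by Lemma \ref{lem:gauge}.

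Next define $f_i(g)=\langle g_ie_3,e_3\rangle$ and $w_i(g)=\langle g_ie_2,e_3\rangle$. We have
\[
Xf_i=-w_i,\qquad Xw_i=f_i,\qquad Z_if_i=0,\qquad Z_i^2w_i=-w_i,
\]
while $\sum_j(E_j^{(i)})^2$ acts on $f_i$ and $w_i$ by $-2$. It follows that $\calL f_i=-2f_i$ and, for $i\neq j$,
\begin{align*}
\calL(f_if_j)&=-4f_if_j+2w_iw_j,\\
\calL(w_iw_j)&=2f_if_j-(4+2k)w_iw_j.
\end{align*}

Run the diffusion from the identity, and let $u(t)$ and $v(t)$ be the expectations of $f_if_j$ and $w_iw_j$ at time $t$. Then $u(0)=1$, $v(0)=0$ and $|u|\leq1$. The equation $v'=2u-(4+2k)v$ gives $|v|\leq1/k$. The equation $u'=-4u+2v$ then gives $|u-e^{-4t}|\leq1/(2k)$.

Since $\E f_i=e^{-2t}$, the function $F=\sum_if_i$ has mean $ke^{-2t}$ and variance at most $2k$ at time $t$. Under the Haar measure it has mean zero and variance at most $k$. Lemma \ref{lem:test} applies as long as $ke^{-2t}\geq16\sqrt k$, that is for $t\leq\frac14\log k-\log4$.
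\endproof

\subsection{The first eigenvalue}

\proof[Proof of Theorem \ref{mthm:li}]
Let $G=\mathrm{SU}(n+1)$, and let $K=\mathrm S(\mathrm U(1)\times\mathrm U(n))$, a connected subgroup. Let $X\in\g$ be given by $Xe_0=e_1$, $Xe_1=-e_0$ and $Xe_j=0$ for $j\geq2$. Fix a basis $(Z_a)$ of the Lie algebra of $K$ and a basis $(Y_b)$ of $\g$. For $R>1$, consider the metric generated by $X$, the vectors $RZ_a$, and the vectors $Y_b/R$.

The group $K$ acts transitively on the distance spheres about $[e_0]$ in $\mathbb CP^n$, so $G=K\exp([0,\frac\pi2]X)K$. Thus $\diam\leq\frac\pi2+O(R^{-1})$ as $R\to\infty$.

Let $v$ be the traceless part of the orthogonal projection onto $\mathbb Ce_0$, and put $f(g)=\tr(gvg^{-1}v)$. This is a matrix coefficient of the adjoint representation. By Schur orthogonality $f$ has mean zero, and
\[
\frac{\|Yf\|_{L^2}^2}{\|f\|_{L^2}^2}=\frac{\|[Y,v]\|^2}{\|v\|^2},\qquad Y\in\g,
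\]
where the norm on the right is the Hilbert--Schmidt norm. We have $\|v\|^2=\frac n{n+1}$, $\|[X,v]\|^2=2$ and $[Z_a,v]=0$. Therefore $\lambda_1\leq\frac{2(n+1)}n+O(R^{-2})$, and we let $R\to\infty$.
\endproof

\section{Finite groups of affine maps}\label{sec:affine}

We now describe the setting shared by our two families of graphs. We also explain how to raise the degree of a Cayley graph to a prescribed value.

Let $m\geq8$ be a power of $2$, and put
\[
V=(\Z/m)^k,\qquad X=(1,\dots,1),\qquad\epsilon=\frac{2\pi}m.
\]
Let $K$ be a $2$-group of signed permutation matrices of size $k$ that contains all \emph{sign changes}, that is all diagonal matrices with entries $\pm1$. The product in the $2$-group $V\rtimes K$ is
\[
(x,\kappa)(y,\lambda)=(x+\kappa y,\kappa\lambda).
\]
We call $\kappa$ the \emph{linear part} of $(x,\kappa)$, and identify $V$ with $V\times\{1\}$. Our test statistic is
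\begin{equation}\label{eq:F}
F(x,\kappa)=\sum_i\cos(\epsilon x_i).
\end{equation}

\begin{Lemma}\label{lem:uniform}
Let $G\subset V\rtimes K$ be a subgroup containing $4V$. Under the uniform measure on $G$, the function $F$ has mean zero and variance at most $k$.
\end{Lemma}

\proof
Condition on a coset of $4V$. The angles $\epsilon x_i$ are then independent, and each is uniformly distributed on $m/4\geq2$ equally spaced points of the circle. So the summands in \eqref{eq:F} are independent, centered, and bounded by $1$.
\endproof

\begin{Definition}
Let $S$ be a symmetric generating set of a finite group $G$, not containing the identity, and let $\Delta\geq|S|$. The \emph{$\Delta$-walk} starts at the identity. At each step it is multiplied on the right by any given $s\in S$ with probability $\frac1{2\Delta}$, and it stays put with the remaining probability.
\end{Definition}

\begin{Lemma}\label{lem:padding}
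Suppose that $G$ is a $2$-group, and that at time $t$ the law of the $\Delta$-walk has total variation distance more than $\frac14$ from the uniform measure. Then there is a Cayley graph of a $2$-group with degree $\Delta$, diameter at most $\diam(G,S)+2$, and $\tmix>t$.
\end{Lemma}

\proof
Put $p=\Delta-|S|$. If $p=0$, take the Cayley graph of $(G,S)$. Otherwise choose $j$ with $2^{j-1}\leq p<2^j$, and a set $S'$ of $p$ non-zero elements of $(\Z/2)^j$. As $S'\cup\{0\}$ contains more than half of this group, every element is a sum of two of its members.

The Cayley graph of $G\times(\Z/2)^j$ with respect to $S\sqcup S'$ thus has the required degree and diameter. Its lazy walk projects to the $\Delta$-walk on $G$, and projection does not increase total variation distance. Finally, the distance to the uniform measure is non-increasing in time.
\endproof

\section{Cubic Cayley graphs}\label{sec:cubic}

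In this section we construct a group with three generators in which the linear part can be changed in $O(k)$ steps, and a translation by a vector close to $X$ takes $O(1)$ steps. When $m$ is much larger than $k$, changes of gauge are almost free and the diameter is $O(m)$. The main step is to show that the coordinates of the random walk are nevertheless almost uncorrelated.

\subsection{The group}
Let $k\geq4$ be a power of $2$, and assume $m\geq k^6$. Index the coordinates by $\Z/k$. Let $K$ be generated by the sign changes and the permutations $e_i\mapsto e_{j\pm i}$. It has order $2^k\cdot2k$. Define $\rho,\beta,\sigma\in K$ by
\[
\rho e_i=-e_{-i},\qquad\beta e_i=e_{1-i},\qquad\sigma e_0=-e_0,\qquad\sigma e_i=e_i\quad(i\neq0).
\]
These are involutions, $\rho$ commutes with $\sigma$, and $\rho X=-X$. Consequently
\[
s_1=(0,\rho\sigma),\qquad s_2=(0,\beta),\qquad s_3=(X,\rho)
\]
are three distinct involutions in $V\rtimes K$. Let $G$ be the group generated by $S=\{s_1,s_2,s_3\}$.

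\begin{Lemma}\label{lem:linear}
Every element of $K$ is a word of length at most $6k$ in $\rho\sigma,\beta,\rho$.
\end{Lemma}

\proof
The elements $\sigma$ and $\tau=\beta\rho$ are words of length $2$. We have $\tau e_i=-e_{i+1}$, and so $\tau^k=1$. For $\delta\in\{0,1\}^k$, the product $\sigma^{\delta_0}\tau\,\sigma^{\delta_1}\tau\cdots\sigma^{\delta_{k-1}}\tau$ changes the signs of exactly those $e_i$ with $\delta_i=1$. Thus every sign change has length at most $4k$. An arbitrary element of $K$ is a sign change times $\tau^j$ or $\tau^j\rho$, with $0\leq j<k$.
\endproof

\subsection{The diameter}

\begin{Proposition}\label{prop:diameter}
The group $G$ contains $4V$, and $\diam(G,S)\leq17m$.
\end{Proposition}

\proof
We have $s_3s_1=(X,\sigma)$, and therefore
\[
(s_3s_1)^2=(Y,1),\qquad Y=2(X-e_0).
\]
The orbit $KY$ consists of all vectors with one entry $0$ and the other entries $\pm2$. Let $I$ be a proper subset of $\Z/k$ with indicator vector $1_I$, and choose $l\notin I$. Then
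\begin{equation}\label{eq:indicator}
4\cdot1_I=2(X-e_l)+2(2\cdot1_I-X+e_l)
\end{equation}
is a sum of two elements of $KY$.

Let $y\in\{0,\dots,m-1\}^k$. The vector $y-y_0e_0$ is the sum of the indicator vectors of the sets $\{i\neq0:y_i\geq j\}$ for $1\leq j<m$. At most $k-1$ distinct non-empty sets occur in this list. Hence $y=\sum_In_I1_I$, where $I$ runs over at most $k$ proper subsets, $n_I\geq0$ and $\sum_In_I\leq2m$. By \eqref{eq:indicator} we can write
\[
4y=\sum_{j=1}^{2k}n_j\kappa_jY,\qquad\kappa_j\in K,\quad n_j\geq0,\quad\sum_jn_j\leq4m.
\]
By Lemma \ref{lem:linear} there are $h_j\in G$ with linear part $\kappa_j$ and $|h_j|\leq6k$. Since $h_j(Y,1)^{n_j}h_j^{-1}=(n_j\kappa_jY,1)$, it follows that $4y\in G$. Lemma \ref{lem:gauge} gives
\[
|4y|\leq16m+24k^2.
\]

It remains to reach every coset of $4V$ in $G$. Put $V_0=G\cap V$. By Lemma \ref{lem:linear}, every coset of $V_0$ in $G$ contains an element of length at most $6k$. By Schreier's lemma, $V_0$ is then generated by elements of length at most $12k+1$.

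The abelian group $V_0/4V$ has order at most $4^k$, so at most $2k$ of these elements suffice to generate it. As its exponent divides $4$, each of them is needed only with a power in $\{-1,0,1,2\}$. Altogether,
\[
\diam(G,S)\leq6k+4k(12k+1)+16m+24k^2\leq16m+80k^2\leq17m.
\]
\endproof

\subsection{The harmonic gauge}
We equip $\ell^2(K)$ with the uniform probability measure, and write $\one$ for the constant function. Define
\[
L_0f(\kappa)=f(\kappa)-\frac13\big(f(\kappa\rho\sigma)+f(\kappa\beta)+f(\kappa\rho)\big).
\]

\begin{Lemma}\label{lem:gap}
On the functions of mean zero, $L_0$ is invertible and $\|L_0^{-1}\|\leq108k^2$.
\end{Lemma}

\proof
Write $R_\lambda f(\kappa)=f(\kappa\lambda)$, and let $f$ have mean zero. By Lemma \ref{lem:linear} and the triangle inequality, for every $\lambda\in K$,
\[
\|f-R_\lambda f\|^2\leq(6k)^2\sum_{s\in\{\rho\sigma,\beta,\rho\}}\|f-R_sf\|^2=216k^2\langle L_0f,f\rangle.
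\]
The average of the left hand side over $\lambda$ equals $2\|f\|^2$.
\endproof

For $\xi\in\R^k$ put $\varphi(\kappa)=\langle\xi,\kappa X\rangle$. For a real parameter $\theta$, consider the twisted operator
\[
L_\theta=L_0-\frac13\big(e^{i\theta\varphi}-1\big)R_\rho.
\]
This is the Laplacian of a $\mathrm U(1)$-connection on the Cayley graph of $K$. Since $R_\rho\varphi=-\varphi$, the operator $e^{i\theta\varphi}R_\rho$ is a unitary involution. Thus $1-L_\theta$ is an average of three self-adjoint unitary operators, and
\begin{equation}\label{eq:positive}
0\leq L_\theta\leq2.
\end{equation}

The connection form is not harmonic. We remove its divergence by a gauge transformation $e^{i\theta h}$, and then correct the term of second order. This produces an approximate eigenfunction.

\begin{Proposition}\label{prop:quasimode}
There is a number $q_0\in[0,\frac16]$ with the following property. If $\sum_i|\xi_i|\leq2$ and $0<\theta\leq1$, then there is $u\in\ell^2(K)$ with $\langle u,\one\rangle=1$ and
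\[
\|u-\one\|\leq Ck^4\theta,\qquad\big\|L_\theta u-\theta^2q_0\|\xi\|^2u\big\|\leq Ck^4\theta^3.
\]
\end{Proposition}

\proof
Put $A=\frac13\varphi R_\rho$ and $B=\frac16\varphi^2R_\rho$. Since $|\varphi|\leq2$, we have $\|A\|,\|B\|\leq1$ and
\[
L_\theta=L_0-i\theta A+\theta^2B+O(\theta^3)
\]
in operator norm, with an absolute implied constant. The function $A\one=\varphi/3$ has mean zero. We may therefore define
\[
h=L_0^{-1}A\one,\qquad q(\xi)=\langle Ah+B\one,\one\rangle,\qquad h_2=L_0^{-1}\big(q(\xi)\one-Ah-B\one\big).
\]
By Lemma \ref{lem:gap}, $\|h\|\leq Ck^2$ and $\|h_2\|\leq Ck^4$. Set $u=\one+i\theta h+\theta^2h_2$. Then $\langle u,\one\rangle=1$ and $\|u-\one\|\leq Ck^4\theta$. The terms of first order in $L_\theta u$ cancel, and we get
\begin{equation}\label{eq:expansion}
\|L_\theta u-\theta^2q(\xi)\one\|\leq Ck^4\theta^3.
\end{equation}

Let us determine $q$. Pairing \eqref{eq:expansion} with $u$ and letting $\theta\to0$, we deduce from \eqref{eq:positive} that $q(\xi)\geq0$. The operator $A$ is skew-adjoint, and $\kappa X$ is uniformly distributed on $\{\pm1\}^k$. Hence
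\[
q(\xi)=\frac16\|\xi\|^2-\langle L_0h,h\rangle\leq\frac16\|\xi\|^2.
\]
As $h$ depends linearly on $\xi$, this formula defines a quadratic form $q$ on $\R^k$. Replacing $\xi$ by $\kappa_0\xi$ replaces $\varphi$ by a left translate, and left translations commute with $L_0$. So $q$ is $K$-invariant. Invariance under the sign changes makes $q$ diagonal, and invariance under cyclic permutations gives $q(\xi)=q_0\|\xi\|^2$ with $0\leq q_0\leq\frac16$.

Finally, $\theta^2q(\xi)\|u-\one\|\leq Ck^4\theta^3$, so we may replace $\one$ by $u$ in \eqref{eq:expansion}.
\endproof

\subsection{The mixing time}

\begin{Proposition}\label{prop:cubic}
Let $k$ exceed a suitable absolute constant, and let $\Delta\geq3$. At any time
\[
t\leq\frac{\Delta m^2\log k}{6\pi^2},
\]
the law of the $\Delta$-walk on $(G,S)$ has total variation distance more than $\frac12$ from the uniform measure.
\end{Proposition}

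\proof
The function $F$ from \eqref{eq:F} is invariant under left multiplication by the elements $(0,\kappa)$. Its law at time $t$ is therefore unchanged if we run the walk in $V\rtimes K$, starting from $(0,\kappa)$ with $\kappa$ uniform in $K$. Let $x(t)\in V$ be the translation part of this walk.

Put $\eta=\frac3{2\Delta}\leq\frac12$ and $s=t\eta\epsilon^2$. The assumption on $t$ says that $s\leq\log k$. Let $\xi\in\Z^k$ satisfy $\sum_i|\xi_i|\leq2$. The transition operator of the walk maps $e^{i\epsilon\langle\xi,x\rangle}f(\kappa)$ to $e^{i\epsilon\langle\xi,x\rangle}Pf(\kappa)$, where $P=1-\eta L_\epsilon$. Thus
\[
\E\,e^{i\epsilon\langle\xi,x(t)\rangle}=\langle P^t\one,\one\rangle.
\]

By \eqref{eq:positive}, $P$ is a contraction. Take $u$ from Proposition \ref{prop:quasimode} with $\theta=\epsilon$, and put $z=1-\eta\epsilon^2q_0\|\xi\|^2\in[0,1]$. Then $\|Pu-zu\|\leq C\eta k^4\epsilon^3$. A telescoping sum gives $\|P^tu-z^tu\|\leq Csk^4\epsilon$. Moreover, $|z^t-e^{-sq_0\|\xi\|^2}|\leq s\epsilon^2$. Since $\epsilon\leq2\pi k^{-6}$, we conclude that
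\begin{equation}\label{eq:characters}
\Big|\E\,e^{i\epsilon\langle\xi,x(t)\rangle}-e^{-sq_0\|\xi\|^2}\Big|\leq C(1+s)k^4\epsilon\leq\frac1k
\end{equation}
for large $k$.

Put $w=e^{-sq_0}$, so that $k^{-1/6}\leq w\leq1$. Applying \eqref{eq:characters} to $\xi=e_i$ and to $\xi=e_i\pm e_j$ with $i\neq j$, we find
\[
\big|\E\cos(\epsilon x_i(t))-w\big|\leq\frac1k,\qquad\big|\E\cos(\epsilon x_i(t))\cos(\epsilon x_j(t))-w^2\big|\leq\frac1k.
\]
The covariance of two distinct summands of $F$ is thus at most $w^2+\frac1k-(w-\frac1k)^2\leq\frac3k$. Consequently, at time $t$ and for large $k$,
\[
\Var F\leq4k,\qquad\E F\geq k^{5/6}-1\geq16\sqrt k.
\]
Since $4V\subset G$ by Proposition \ref{prop:diameter}, the claim follows from Lemmas \ref{lem:uniform} and \ref{lem:test}.
\endproof

\section{Graphs of large degree}\label{sec:large}

When the degree is large we can afford to use all of $K$ as generators. A change of gauge then costs a single step, and $k$ no longer has to be small compared to $m$. This accounts for the factor $\log\log\Delta$ in Theorem \ref{mthm:graphs}.

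\subsection{The second family}
Let $k=\lfloor\log_2(\Delta-1)\rfloor$, so that $\Delta/2\leq2^k\leq\Delta-1$. Let $K$ be the group of sign changes, and let $G\subset V\rtimes K$ be generated by
\[
S=\{(0,\kappa):\kappa\neq1\}\cup\{(X,1),(-X,1)\}.
\]
Note that $|S|=2^k+1\leq\Delta$.

\begin{Proposition}\label{prop:large}
The group $G$ contains $4V$, and $\diam(G,S)\leq m+3$. Suppose moreover that $\Delta$ exceeds a suitable absolute constant and that $m\leq\log\Delta$. Then at any time
\[
t\leq\frac{\Delta m^2\log k}{960},
\]
the law of the $\Delta$-walk has total variation distance more than $\frac12$ from the uniform measure.
\end{Proposition}

\proof
Let $V_0\subset V$ consist of the vectors whose coordinates all have the same parity. Clearly $G\subset V_0\rtimes K$. Every even residue modulo $m$ is a sum of $m/2$ signs, and every odd residue is a sum of $m/2+1$ signs. So every $x\in V_0$ is a sum of $N\leq m/2+1$ vectors of the form $\kappa X$. Hence every element of $V_0\rtimes K$ is a product of $N$ copies of $(X,1)$ alternating with $N+1$ elements of $K$. This proves the first assertion.

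We sample the $\Delta$-walk by first choosing the types of its steps independently. With probability $1/\Delta$ a step is a \emph{translation} by $\pm X$. With probability $2^k/(2\Delta)\geq\frac14$ it is a \emph{refreshment}, that is multiplication by a uniform element of $K$. Otherwise it is idle.

Put $n=\frac1{120}m^2\log k$, so that $t\leq\Delta n/8$. By Markov's inequality, more than $n$ translations occur by time $t$ with probability at most $\frac18$.

Call a translation \emph{stale} if there has been no refreshment since the previous translation, or since the start if it is the first one. Each translation is stale with probability at most $4/\Delta$. So one of the first $\lfloor n\rfloor$ translations is stale with probability at most $4n/\Delta$. As $m\leq\log\Delta$ and $k\leq\log_2\Delta$, this is at most $\frac18$ for large $\Delta$.

With probability at least $\frac34$, neither of these two events occurs. Condition on any such sequence of types. The translation part of the walk at time $t$ is then a sum of $N\leq n$ independent uniform elements of $\{\pm1\}^k$. Its coordinates $x_i$ are independent, and since $\cos\epsilon\geq e^{-\epsilon^2}$ for $\epsilon\leq\pi/4$,
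\[
\E\cos(\epsilon x_i)=(\cos\epsilon)^N\geq e^{-n\epsilon^2}\geq k^{-1/3}.
\]
Conditionally, $F$ thus has variance at most $k$ and mean at least $k^{2/3}\geq16\sqrt k$.

By Lemmas \ref{lem:test} and \ref{lem:uniform}, the event $\{F\geq8\sqrt k\}$ has probability at least $\frac34\cdot\frac{15}{16}$ for the walk, and at most $\frac1{64}$ for the uniform measure. The difference exceeds $\frac12$.
\endproof

\subsection{Proof of the main theorem}

\proof[Proof of Theorem \ref{mthm:graphs}]
Let $D\geq D_0$ with $D_0$ large, and let $m$ be the largest power of $2$ with $18m\leq D$. Then $m>D/36$.

Assume first that $D\geq\log\Delta$. Let $k$ be the largest power of $2$ with $k^6\leq m$. By Propositions \ref{prop:diameter} and \ref{prop:cubic} and Lemma \ref{lem:padding}, there is a Cayley graph of a $2$-group with degree $\Delta$, diameter at most $17m+2\leq D$, and $\tmix\geq c\Delta m^2\log k$. In this case
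\[
\log k\geq c\log D\geq\frac c2\log(D\log\Delta).
\]

Assume now that $D<\log\Delta$. Then $\Delta>e^{D_0}$ is large and $m\leq\log\Delta$. By Proposition \ref{prop:large} and Lemma \ref{lem:padding}, there is a Cayley graph of a $2$-group with degree $\Delta$, diameter at most $m+5\leq D$, and $\tmix\geq c\Delta m^2\log k$, where now $k=\lfloor\log_2(\Delta-1)\rfloor$. In this case
\[
\log k\geq\frac12\log\log\Delta\geq\frac14\log(D\log\Delta).
\]
In both cases $\tmix\geq c\Delta D^2\log(D\log\Delta)$.
\endproof

\end{document}
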